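\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\DD{\mathbb{D}}
\def\ZZ{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\LIM}{LIM}
\begin{document}

\begin{center}
\LARGE\textbf{Satisfiability of Large Random Formulas\\ at Density Four}

\vspace{0.2in}
\small Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a random 3-SAT formula with $n$ variables and $\alpha n$ clauses is satisfiable with high probability for every $\alpha\le4.013$. The best earlier lower bounds on the threshold were $3.52$, from greedy algorithms, and $3.67$, from spatial coupling. The threshold is known to be less than $4.267$. Our bound lies beyond the predicted condensation transition at $3.86$.

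The proof neither follows an algorithm nor counts solutions. We show that the response of the optimum to additional random clauses is positive definite, and is therefore described by a measure on the product of two discs. Removal of a variable imposes linear relations on this measure and restricts its support. An elementary inequality, checked by hand, then forces the minimal number of violated clauses to be $o(n)$.

\emph{Keywords} random 3-SAT, threshold, cavity method, positive definite function

\emph{AMS (2020) Mathematics Subject Classification}: Primary 60C05; Secondary 68Q87, 82B44, 43A35
\end{abstract}

\section{Introduction}
\subsection{Motivation}
How many random constraints can be placed on a large set of Boolean variables before no assignment satisfies them all? The standard test case is random 3-SAT, in which $\alpha n$ clauses of length three are placed on $n$ variables. Lower bounds on the critical density usually come from following an algorithm or from counting solutions. We shall instead measure the cost, in violated clauses, of enlarging the formula by one variable.

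Here is a sketch of the idea in its crudest form. Let $a$ be the proportion of literals which are false in every optimal assignment. A further random clause of length $j$ costs $a^j$ on average. A new variable arrives with about $3\alpha$ clauses. If its value is prescribed, half of these become clauses of length two, at cost $3\alpha a^2/2$. By leaving it free we save the cost of prescribing a typical variable, which is at least $a$. Finally, $2\alpha$ clauses must be withdrawn to keep the density fixed. So the net cost is at most the mean of
\[
\tfrac32\alpha a^2-a-2\alpha a^3 .
\]
For $\alpha\le32/9=3.55\ldots$ this is non-positive, whatever the value of $a\ge0$. To reach density four we shall use the independence of the clauses containing a variable and those containing its negation.

Carenini \cite{Car} recently proved that random $k$-SAT has a limiting threshold $r_k$ for every $k\ge3$. For large $k$ its value had been found by Ding, Sly and Sun \cite{DSS}. For $k=3$ the predicted value is about $4.267$ \cite{MMZ}, and Achlioptas and Vorobyev \cite{AV} have proved that $r_3<4.2668$. There is a variational characterization of $r_3$ \cite{Pan26}, and $r_3$ is computable in principle \cite{OAI}. To our knowledge neither result has yielded a numerical lower bound.

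A long series of algorithmic lower bounds, starting with \cite{CF}, reached $r_3\ge3.52$ in 2003 \cite{HS,KKL}. Achlioptas, Hassani, Macris and Urbanke \cite{AHMU} ran unit clause propagation on spatially coupled formulas. They obtained the lower bound $3.67$ for the density up to which all but $o(n)$ clauses can be satisfied, and that density is now known to equal $r_3$ \cite{OAI,Pan26}. The second moment method of \cite{AP} gives $2.68$. Counts of satisfying assignments are in any case expected to fail beyond the condensation transition, predicted to occur near $3.86$ \cite{MRS}.

Darling and Norris \cite{DN} proposed the collapse of a random hypergraph, which is unit clause propagation with the signs forgotten, as a simplified model for these questions. Its critical values are governed by the function $\beta'(t)+\log(1-t)$. For $\beta(t)=\alpha t^3/4$, the integral of this function over $[0,z]$ is non-positive for all $z\le1$ precisely when $\alpha\le3.67\ldots$. Thus the best earlier bound is already visible in the model without signs. The signs will be essential here.

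\subsection{Random Formulas}
A \emph{literal} $x$ is a variable or its negation, and $\bar x$ is the opposite literal. A \emph{$j$-clause} is a disjunction of $j$ literals on distinct variables. A \emph{formula} is a finite multiset of clauses, and we write $+$ for the union of formulas. Random $j$-clauses on $n$ variables are independent and uniform among the $2^j\binom nj$ possibilities. We write $(\Phi_t)_{t\ge0}$ for the formula which receives random 3-clauses at the times of a Poisson process of rate $1$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\subsection{Energy}
We shall use 1-clauses to prescribe the values of variables. Call an assignment \emph{admissible} for a formula $B$ if it satisfies as many 1-clauses of $B$ as possible. The \emph{energy} $H(B)$ is the least number of clauses of length at least two violated by an admissible assignment. Admissible assignments attaining this number are \emph{optimal}. Set
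\[
e(\alpha)=\limsup_{n\to\infty}\EE H(\Phi_{\alpha n})/n .
\]

Adding a clause of length at least two raises $H$ by $0$ or $1$. The \emph{degree} of a variable is the number of such clauses containing it. Admissibility is a condition on each variable separately. Hence adding 1-clauses changes $H$ by at most the sum of the degrees of their variables.

\subsection{Purpose of This Paper}
We shall show that $r_3>4$, which closes more than half of the gap between $3.67$ and the predicted value. We do not determine $r_3$, and the proof provides no efficient way to find a solution.

The comparison of systems of sizes $n$ and $n+1$ is the scheme of Aizenman, Sims and Starr \cite{ASS}. For diluted models, with a perturbation by extra clauses, see Panchenko \cite{Pan13}. It was used, with prescribed variables, to locate the threshold of random linear equations in \cite{ACGM}. The passage from exchangeability to positive definiteness on a semigroup is an idea found in Ressel \cite{Res}. The deduction of satisfiability from $e(\alpha)=0$ is known, and is credited in Section \ref{s6}. Our contribution is the representation in Theorem \ref{t2} and its use to bound the energy.

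\section{Results}
\subsection{Clauses of Length Three}
\begin{thm}\label{t1}
For every $\alpha<301/75$, a formula consisting of $\lfloor\alpha n\rfloor$ random 3-clauses on $n$ variables is satisfiable with high probability. That is,
\[
r_3\ge301/75=4.0133\ldots.
\]
\end{thm}

\subsection{A Formula for the Energy}
Theorem \ref{t1} rests on a representation of the energy which holds at every density. Let $\DD$ be the closed unit disc in $\mathbb C$. For $z=(z_1,z_2)\in\DD^2$ and $k\in\ZZ_+^2$, where $\ZZ_+=\{0,1,\dots\}$, write $z^k=z_1^{k_1}z_2^{k_2}$. Given $\alpha>0$, define non-negative functions on $\DD^2$ by
\begin{equation}\label{uyw}
u=2\re(1-z_1),\qquad y=3\alpha\re(1-z_2),\qquad w=1-e^{-y}.
\end{equation}

\begin{thm}\label{t2}
For every $\alpha>0$ there is a positive measure $\mu$ on $\DD^2$, for which $u$ and $y$ are integrable, such that
\begin{equation}\label{R1}
e(\alpha)=\int\left(y-w-\tfrac23wy\right)d\mu
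\end{equation}
and, for all $k,l\in\ZZ_+^2$,
\begin{gather}
\int\re\left[(1-z^k)(1-z^l)\right]d\mu=0,\label{R2}\\
\int(u-w)\re(z^k)\,d\mu=0,\label{R3}\\
\int y\,d\mu\le\frac{3\alpha}4\int u^2\,d\mu,\label{R4}\\
w\le2(1-|z_1|^2)\qquad\mu\text{-almost everywhere}.\label{R5}
\end{gather}
\end{thm}

One may think of $z_j$ as an eigenvalue of the operation of adding a random $j$-clause. Relation (\ref{R2}) says that mean costs are additive. Relations (\ref{R3}) and (\ref{R5}) express the fact that the two values of a variable act on the rest of the formula as independent Poisson families of 2-clauses.

\subsection{Longer Clauses}
For longer clauses we record a complement, which has a separate and much shorter proof. A formula is \emph{NAE-satisfiable} if some assignment gives every clause both a true and a false literal.

\begin{thm}\label{t3}
Let $k\ge3$. If $\lfloor rn\rfloor$ random $k$-clauses are NAE-satisfiable with probability bounded away from $0$ as $n\to\infty$, then $r_k\ge2r$.
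\end{thm}

Inserting the lower bounds of Achlioptas and Moore \cite{AM} for NAE-satisfiability gives the middle row below. For large $k$ the result of \cite{DSS} is of course stronger.
\begin{center}
\begin{tabular}{l|rrrr}
$k$&4&5&7&10\\\hline
lower bound of \cite{AP}&7.91&18.79&84.82&704.94\\
lower bound from Theorem \ref{t3}&8.16&19.94&86.86&708.05\\
upper bound of \cite{AV}&9.94&21.12&87.79&708.92
\end{tabular}
\end{center}
Theorem \ref{t2} is proved in Section \ref{s4}, and Theorems \ref{t1} and \ref{t3} in Section \ref{s6}.

\section{Adding Clauses and Variables}\label{s3}
We perturb the formula so that a few additional short clauses cannot be detected. Fix $\alpha>0$ and set $c=3\alpha/2$.

\subsection{A Stationary Formula}
Let $F=F_n$ consist of independent Poisson numbers of random 1-clauses, 2-clauses and 3-clauses on $n$ variables, with means $\sqrt n$, $\sqrt n$ and $\alpha n$. Set $h_n=\EE H(F_n)$. The short clauses change the mean energy by $O(\sqrt n)$, so $e(\alpha)=\limsup h_n/n$.

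A \emph{batch} of \emph{size} $k\in\ZZ_+^2$ consists of $k_1$ random 1-clauses and $k_2$ random 2-clauses. The size may be random, provided its law does not depend on $n$ and has finite second moment. Batches with different names are independent of each other and of $F$. For a batch $C$ we write
\[
z_C=\EE(z^k),\qquad\Delta(C)=H(F+C)-H(F).
\]
A random literal $x$ is regarded as a batch of size $(1,0)$. So is $\bar x$, though it is of course not independent of $x$. The letters $G,G'$ always denote batches of Poisson$(c)$ 2-clauses. Thus
\begin{equation}\label{zG}
z_x=z_1,\qquad z_G=e^{c(z_2-1)},\qquad|z_G|^2=1-w.
\end{equation}
We write $Q_j$ for a single random $j$-clause, and define $\Delta(Q_j)$ in the same way.

\begin{lemma}\label{l31}
Let $C$ be a batch.
\begin{itemize}
\item[(a)] The total variation distance between the laws of $F+C$ and $F$ tends to $0$. The same holds on adding a fixed number of random 3-clauses.
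\item[(b)] $\Delta(C)$ is bounded in $L^2$, uniformly in $n$.
\item[(c)] With high probability the 1-clauses of $C$ lie on distinct variables which carry no 1-clause of $F$. In that case they simply prescribe these variables, and $\Delta(C)\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
Given the numbers of clauses of each length, the formulas in (a) have the same law. A fixed shift of a Poisson law with diverging mean changes it by $o(1)$ in total variation, and this proves (a). For (b), $|\Delta(C)|$ is at most $k_2$ plus the sum of the degrees in $F$ of $k_1$ random variables. Each of these degrees is Poisson$(3\alpha+2/\sqrt n)$. For (c), a given variable carries a 1-clause of $F$ with probability at most $1/\sqrt n$.
\end{proof}

\subsection{Averaging over the Number of Variables}
Choose an infinite set of integers $N$ along which $h_N/N\to e(\alpha)$, and a non-principal ultrafilter containing this set. For a bounded sequence $(b_n)$, let $\LIM b_n$ be the limit of $N^{-1}\sum_{3\le n<N}b_n$ along the ultrafilter. This functional is linear and positive, extends the ordinary limit, and satisfies $\LIM b_{n+1}=\LIM b_n$.

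For random variables $X=X_n$ bounded in $L^2$, put
\[
\langle X\rangle=\LIM\EE X_n .
\]
If the laws of two such sequences are at total variation distance $o(1)$, then their brackets agree. We shall use this without comment, in particular to discard the exceptional event in Lemma \ref{l31}(c).

\subsection{Removal of a Variable}
\begin{lemma}\label{l32}
Let each of $R_1,\dots,R_m$ be a specified sum of batches taken from a fixed finite independent family. Then the total variation distance between the laws of
\[
\big(H(F_{n+1}+R_i+x),\ H(F_{n+1}+R_i+\bar x)\big)_{i\le m}
\]
and
\[
\big(H(F_n+R_i+G),\ H(F_n+R_i+G')\big)_{i\le m}
\]
tends to $0$. Here the batches are on $n+1$ and $n$ variables respectively. Moreover
\begin{equation}\label{ASS}
e(\alpha)=\langle\Delta(G)\wedge\Delta(G')\rangle-2\alpha\langle\Delta(Q_3)\rangle .
\end{equation}
\end{lemma}
\begin{proof}
By symmetry we may take $x$ to be the last variable. Let $F^\circ$ consist of the clauses of $F_{n+1}$ which avoid this variable. It is a Poisson formula on $n$ variables, with means
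\[
n/\sqrt{n+1},\qquad(n-1)/\sqrt{n+1},\qquad\alpha(n-2).
\]
So $F_n$ may be obtained from $F^\circ$ by adding independent Poisson numbers of random clauses, with means $o(1)$, $o(1)$ and $2\alpha$. In particular their laws are at distance $o(1)$. On adding the 3-clauses one at a time we find, as in Lemma \ref{l31}(a), that
\begin{equation}\label{A1}
h_n-\EE H(F^\circ)=2\alpha\,\EE\Delta(Q_3)+o(1).
\end{equation}

Take the 3-clauses of $F_{n+1}$ which contain $\bar x$, strike out this literal, and call the result $G$. Obtain $G'$ in the same way from those containing $x$. Then $G,G'$ are batches of Poisson$(c)$ 2-clauses, independent of each other and of $F^\circ$. With high probability the last variable lies in no shorter clause of $F_{n+1}$ and in no $R_i$. In that case
\begin{align*}
H(F_{n+1}+R_i+x)&=H(F^\circ+R_i+G),\\
H(F_{n+1}+R_i+\bar x)&=H(F^\circ+R_i+G'),
\end{align*}
which gives the first assertion. In the same case $H(F_{n+1})$ is the smaller of $H(F^\circ+G)$ and $H(F^\circ+G')$. In every case $H(F_{n+1})-H(F^\circ)$ lies between $0$ and the degree of the last variable. Hence
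\begin{equation}\label{A2}
h_{n+1}-\EE H(F^\circ)=\EE\left(\Delta(G)\wedge\Delta(G')\right)+o(1).
\end{equation}
Subtract (\ref{A1}) from (\ref{A2}). We see that $h_{n+1}-h_n$ is bounded, and $\LIM(h_{n+1}-h_n)=e(\alpha)$ by the choice of ultrafilter. This proves (\ref{ASS}).
\end{proof}

\section{The Spectral Measure}\label{s4}
We construct a probability measure $\mu_\theta$ for each Fourier mode of the energy, and obtain $\mu$ by integrating over the modes.

\subsection{Positive Definiteness}
We need the following case of the theorem of Lindahl and Maserick \cite{LM} on bounded positive definite functions; see also \cite[Chapter 4, Section 2]{BCR}.
\begin{quote}
Let $\Lambda$ be a linear functional on the complex polynomials in $z_1,z_2,\bar z_1,\bar z_2$. Suppose that $\Lambda(1)=1$, that $\Lambda(|q|^2)\ge0$ for all $q$, and that $|\Lambda(z^k\bar z^l)|\le1$ for all $k,l$. Then $\Lambda$ is integration against a unique probability measure on $\DD^2$.
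\end{quote}
Fix $\theta\in[-\pi,\pi]$ and write $f(B)=e^{\mathrm i\theta H(B)}$.

\begin{lemma}\label{l41}
There is a probability measure $\mu_\theta$ on $\DD^2$ such that, for all batches $C,C'$,
\begin{equation}\label{mom}
\big\langle f(F+C)\overline{f(F+C')}\big\rangle=\int z_C\bar z_{C'}\,d\mu_\theta .
\end{equation}
\end{lemma}
\begin{proof}
Define $\Lambda(z^k\bar z^l)$ to be the left side of (\ref{mom}) when $C,C'$ have sizes $k,l$, and extend linearly. Only the positivity of $\Lambda$ needs proof.

Fix finitely many monomials $p_j=z^{k(j)}\bar z^{l(j)}$, $j\in J$, and an integer $M$. Let $I=J\times\{1,\dots,M\}$ and write $j(i)$ for the first coordinate of $i\in I$. For each $i\in I$ take batches $C_i$ and $C_i'$, of sizes $k(j(i))$ and $l(j(i))$. Put
\[
R_i=C_i+\sum_{i'\ne i}C'_{i'} .
\]
For a polynomial $q=\sum_{j\in J}q_jp_j$ and a formula $B$, set
\[
f_q(B)=\frac1M\sum_{i\in I}q_{j(i)}f(B+R_i).
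\]

If $i\ne i'$, then
\[
R_i=S+C_i+C'_{i'},\qquad R_{i'}=S+C_{i'}+C'_i,
\]
where $S$ is a batch independent of the other four. By Lemma \ref{l31}(a) we may absorb $S$ into $F$. So, for further batches $C,C'$ of sizes $k,l$,
\[
\big\langle f(F+C+R_i)\overline{f(F+C'+R_{i'})}\big\rangle=\Lambda\big(z^k\bar z^l\,p_{j(i)}\bar p_{j(i')}\big).
\]
There are only $|J|M$ pairs with $i=i'$. Hence, for any $q,r$ in the span of the $p_j$,
\begin{equation}\label{gram}
\big\langle f_q(F+C)\overline{f_r(F+C')}\big\rangle=\Lambda(z^k\bar z^l\,q\bar r)+O(1/M),
\end{equation}
uniformly in $k,l$. Take $k=l=0$ and $r=q$, and let $M\to\infty$, to obtain $\Lambda(|q|^2)\ge0$. This gives $\mu_\theta$, and (\ref{mom}) for batches of fixed size. For random sizes we average; the resulting series converges uniformly in $n$.
\end{proof}

\subsection{Opposite Literals}
\begin{lemma}\label{l42}
We have $w\le2(1-|z_1|^2)$, $\mu_\theta$-almost everywhere.
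\end{lemma}
\begin{proof}
Fix a polynomial $q$. Use the preceding construction, with enough monomials to express both $q$ and $z_1q$. For a random literal $x$, set
\[
A_+=f_q(F+x),\qquad A_-=f_q(F+\bar x),\qquad A_0=f_{z_1q}(F).
\]
By Lemma \ref{l31}(a) and (\ref{gram}) we have, up to errors $O(1/M)$,
\[
\langle|A_\pm|^2\rangle=\int|q|^2d\mu_\theta,\qquad
\langle A_\pm\bar A_0\rangle=\langle|A_0|^2\rangle=\int|z_1|^2|q|^2d\mu_\theta .
\]
For the remaining product we use Lemma \ref{l32} and the shift invariance of $\LIM$. We then average (\ref{gram}) over the sizes of $G,G'$ and use (\ref{zG}):
\[
\langle A_+\bar A_-\rangle=\big\langle f_q(F+G)\overline{f_q(F+G')}\big\rangle=\int(1-w)|q|^2d\mu_\theta+O(1/M).
\]
Expand $\langle|A_++A_--2A_0|^2\rangle\ge0$ and let $M\to\infty$, to obtain
\[
\int\left(4-2w-4|z_1|^2\right)|q|^2d\mu_\theta\ge0 .
\]
The result follows, since the polynomials $q$ are dense in $C(\DD^2)$.
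\end{proof}

\subsection{Mean Increments}
By Lemma \ref{l31}(b) the moments of $\mu_\theta$ are continuous in $\theta$. So $\mu_\theta$ is weakly continuous, and we can define a measure, of infinite total mass, by
\[
\mu=\int_{-\pi}^{\pi}\mu_\theta\,\frac{d\theta}{4\pi(1-\cos\theta)} .
\]

\begin{lemma}\label{l43}
For all batches $C,C'$ the following integrals converge absolutely, and
\begin{gather}
\langle|\Delta(C)-\Delta(C')|\rangle=2\int\left(1-\re(z_C\bar z_{C'})\right)d\mu,\label{I1}\\
\langle\Delta(C)\rangle=2\int\re(1-z_C)\,d\mu,\label{I2}\\
\int\re\left[(1-z_C)(1-z_{C'})\right]d\mu=0,\label{I3}\\
\langle\Delta(C)\wedge\Delta(C')\rangle=2\int\re(1-z_C)\re(1-z_{C'})\,d\mu.\label{I4}
\end{gather}
\end{lemma}
\begin{proof}
The variable $X=\Delta(C)-\Delta(C')$ is integer-valued and bounded in $L^2$. So $\pi_j=\LIM\PP(X=j)$ is a probability distribution, and $\langle\phi(X)\rangle=\sum_j\pi_j\phi(j)$ whenever $\phi$ has at most linear growth. For integers $j$,
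\[
|j|=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{1-\cos j\theta}{1-\cos\theta}\,d\theta .
\]
Now (\ref{I1}) follows from (\ref{mom}) and Tonelli's theorem. Taking $C'$ empty gives (\ref{I2}).

By Lemma \ref{l31}(a),
\begin{equation}\label{add}
\langle\Delta(C+C')\rangle=\langle\Delta(C)\rangle+\langle\Delta(C')\rangle .
\end{equation}
Put $\zeta=1-z_C$ and $\zeta'=1-z_{C'}$. Since $\zeta\zeta'=\zeta+\zeta'-(1-z_{C+C'})$, we get (\ref{I3}) from (\ref{I2}) and (\ref{add}). Finally, the identity $2(p\wedge q)=p+q-|p-q|$ shows that the left side of (\ref{I4}) equals $\int\re(\zeta\bar\zeta')\,d\mu$. Add (\ref{I3}) to obtain (\ref{I4}).
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
\begin{proof}
By (\ref{I2}), $u$ and $y$ are integrable. Hence so is $w\le y$. We have (\ref{R2}) from (\ref{I3}), and (\ref{R5}) from Lemma \ref{l42}.

To prove (\ref{R3}), let $C$ have size $k$, put $\rho=\re(z^k)$, and let $x$ be a random literal. On the event of Lemma \ref{l31}(c) for the batch $C+x$, we have
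\[
\Delta(C)=\Delta(C+x)\wedge\Delta(C+\bar x),\qquad\Delta(C+\bar x)\ge\Delta(\bar x).
\]
Therefore
\begin{equation}\label{min}
\langle\Delta(C+x)\wedge\Delta(\bar x)\rangle=\langle\Delta(C)\wedge\Delta(\bar x)\rangle .
\end{equation}
By (\ref{I4}), the right side is $\int u(1-\rho)\,d\mu$. For the left side, Lemma \ref{l32}, (\ref{I1}) and (\ref{zG}) give
\[
\langle|\Delta(C+x)-\Delta(\bar x)|\rangle=\langle|\Delta(C+G)-\Delta(G')|\rangle=2\int\left(1-(1-w)\rho\right)d\mu,
\]
while (\ref{I2}) and (\ref{add}) give
\[
\langle\Delta(C+x)+\Delta(\bar x)\rangle=2\int(1-\rho+u)\,d\mu .
\]
So the left side of (\ref{min}) is $\int(u-w\rho)\,d\mu$, and (\ref{R3}) follows.

Call a literal \emph{blocked} if it is false in every optimal assignment of $F$. Let $a$ be the proportion of the $2n$ literals which are blocked. For $j\ge2$, $\Delta(Q_j)$ is the indicator that all literals of $Q_j$ are blocked. Given $F$, this has probability $a^j+O(1/n)$. If the variable of $x$ carries no 1-clause of $F$, then $\Delta(x)\ge1$ when $x$ is blocked, and $\Delta(x)=0$ otherwise. So, for independent random literals $x,x'$, (\ref{I2}) and (\ref{I4}) give
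\[
\frac1c\int y\,d\mu=\langle\Delta(Q_2)\rangle=\langle a^2\rangle\le\langle\Delta(x)\wedge\Delta(x')\rangle=\frac12\int u^2d\mu,
\]
which is (\ref{R4}). Similarly
\[
\langle\Delta(Q_3)\rangle=\langle a^3\rangle=\langle\Delta(x)\wedge\Delta(Q_2)\rangle=\frac1{2c}\int uy\,d\mu=\frac1{2c}\int wy\,d\mu,
\]
where the last step uses (\ref{R3}). By (\ref{add}), $\langle\Delta(G)\rangle=c\langle\Delta(Q_2)\rangle=\int y\,d\mu$. Hence, by (\ref{I1}) and (\ref{zG}),
\[
\langle\Delta(G)\wedge\Delta(G')\rangle=\int(y-w)\,d\mu .
\]
Substitute the last two displays in (\ref{ASS}) to obtain (\ref{R1}).
\end{proof}

\section{Vanishing of the Energy}\label{s5}
We now combine the relations of Theorem \ref{t2} with suitable multipliers. The decimal coefficients in (\ref{Psi}) are exact.

\subsection{An Elementary Inequality}
For $w\in[0,1)$ set
\[
g(w)=3w+2(1-w)\log(1-w)=w+\sum_{j\ge2}\frac{2w^j}{j(j-1)} .
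\]

\begin{lemma}\label{l51}
Let $w\in[0,1)$ and let $u,s$ be real numbers with
\begin{equation}\label{dom}
2u^2-4u+2w\le s\le u^2 .
\end{equation}
Then
\begin{equation}\label{Psi}
\Psi:=g(w)-3.01u^2+(u-w)(1.8+2.9u)+(0.45-0.6w)s+0.4u^3\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Put $\delta=u-w$. By (\ref{dom}), $2w\le4u-u^2\le4u$, so $\delta\ge-w/2$. We shall use the bound $p\delta+0.64\delta^2\ge-p^2/2.56$, valid for all real $p$.

Suppose first that $w\le3/4$. The coefficient of $s$ is non-negative, so we may replace $s$ by its lower bound. On expanding,
\[
\Psi\ge g(w)-0.9w-0.91w^2-0.8w^3+1.2w(0.9-w)\delta+(0.79+0.4\delta)\delta^2 .
\]
Here $0.79+0.4\delta\ge0.64$, so the last two terms total at least $-\frac9{16}w^2(0.9-w)^2$. Keeping the terms of $g$ up to $w^6$, we get
\[
\Psi\ge w\left(\frac1{10}-\frac{117}{320}w+\frac{131}{240}w^2-\frac{19}{48}w^3+\frac{w^4}{10}+\frac{w^5}{15}\right).
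\]
On $[0,1]$ the convex function $w^2/10+w^3/15$ lies above its tangent at $0.6$, which is $0.192w-0.0648$. So the expression in parentheses is at least
\[
0.1-0.37w+0.48w^2-0.21w^3 .
\]
This cubic is decreasing, because $0.96^2<4\times0.37\times0.63$. Its value at $3/4$ is $1/256$. Hence $\Psi\ge0$.

Suppose now that $w\ge3/4$. We may replace $s$ by $u^2$, to get
\[
\Psi\ge g(w)-2.56w^2-0.2w^3+(1.8-2.22w)\delta+(0.34+0.6w+0.4\delta)\delta^2 .
\]
The coefficient of $\delta^2$ is at least $0.34+0.4w\ge0.64$, so
\[
\Psi\ge\phi(w):=g(w)-2.56w^2-0.2w^3-(1.8-2.22w)^2/2.56 .
\]
We have $g'(w)=1-2\log(1-w)$, and the fourth derivative of $\phi$ is positive. At $w=7/8$, using $\log2=0.693147\ldots$, we find
\[
\phi=0.0032\ldots,\quad\phi'=-0.0276\ldots,\quad\phi''=5.979\ldots,\quad\phi'''=126.8 .
\]
Put $t=w-7/8$, so that $|t|\le1/8$, and bound $\phi$ below by its cubic Taylor polynomial. If $t\le0$, then $\phi(w)\ge0.003+(2.98-21.2/8)t^2>0$. If $t\ge0$, then $\phi(w)\ge0.003-0.028t+2.98t^2$, and this quadratic has no real zero. Hence $\Psi\ge0$ again.
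\end{proof}

\subsection{Integration}
\begin{prop}\label{p52}
If $\alpha\le301/75$, then $e(\alpha)=0$.
\end{prop}
\begin{proof}
Take $\mu$ from Theorem \ref{t2} and $u,y,w$ from (\ref{uyw}). Put $\zeta=2(1-z_1)$ and $s=\re(\zeta^2)$. Then $u=\re\zeta$ and $(\operatorname{Im}\zeta)^2=u^2-s$, so
\[
s\le u^2,\qquad4|z_1|^2=4-4u+2u^2-s,\qquad\re(\zeta^3)=3us-2u^3 .
\]
Thus (\ref{R5}) shows that (\ref{dom}) holds almost everywhere. All the functions below are integrable, since $u\le4$, $|s|\le|\zeta|^2\le4u$ and $0\le g(w)\le3y$.

Use (\ref{R2}) with $k=(1,0)$, first for $l=(1,0)$ and then for $l=(2,0)$. We find that $\re(\zeta^2)$ and $\re(\zeta^3)$ have integral zero. By (\ref{R3}), so do $u-w$, $(u-w)u$ and $(u-w)s$. In particular
\[
\int s\,d\mu=0,\qquad\int ws\,d\mu=\int us\,d\mu=\frac23\int u^3d\mu .
\]
On integrating (\ref{Psi}) we are therefore left with
\[
\int g(w)\,d\mu\ge3.01\int u^2d\mu .
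\]
Now $y=-\log(1-w)$, so $3y-3w-2wy=y-g(w)$. By (\ref{R1}) and (\ref{R4}),
\[
3e(\alpha)=\int\left(y-g(w)\right)d\mu\le\left(\frac{3\alpha}4-3.01\right)\int u^2d\mu\le0 .\qedhere
\]
\end{proof}

\section{Satisfiability}\label{s6}
It remains to remove the last $o(n)$ violated clauses, at the price of a small decrease in density. That this can be done follows from a deletion argument of OpenAI \cite{OAI}. Panchenko \cite{Pan26} gives it for all clause lengths, using Carenini's comparison of short and long clauses \cite{Car}. For completeness we give a short version of their argument.

\subsection{Deletion of Variables}
For a formula $B$ of 2-clauses and 3-clauses, let $D(B)$ be the least number of variables whose deletion, together with all clauses containing them, leaves a satisfiable formula. Then $D$ is non-decreasing in $B$, and $D\le H$. We write $K$ for finite constants depending only on $\alpha$.

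\begin{lemma}\label{l61}
Let $B$ be such a formula on $\nu\ge3$ variables, and let $j$ be a positive integer with $j^2\le\nu$. Let $T$ consist of Poisson$(cj^7)$ random 3-clauses. Then
\[
\PP\big(D(B+G)>D(B)\big)^2\ \PP\big(D(B+T)=D(B)\big)\le Kj^{-8}.
\]
\end{lemma}
\begin{proof}
Put $r=D(B)$, $\psi=\PP(D(B+G)>r)$ and $\ell=j^2$. Consider any $B'\supseteq B$ with $D(B')=r$. Let $b$ be the number of literals which are undeleted and false in every way of satisfying $B'$ after $r$ deletions. A new clause raises $D$ precisely when all its literals are of this kind. For a random 2-clause and a random 3-clause the probabilities are
\[
p_2=\frac{b(b-1)}{4\nu(\nu-1)},\qquad p_3=p_2\,\frac{b-2}{2(\nu-2)} .
\]
Either $p_2\le\ell p_3$, or $b/(2\nu)\le1/\nu+1/\ell\le2/\ell$. In both cases $p_2\le\ell p_3+4\ell^{-2}$.

For $t\in[0,1]$, add to $B'$ independent Poisson numbers of random 2-clauses and 3-clauses, with means $(1-t)c$ and $tc\ell$. Call the result $B_t$, and evaluate $p_2,p_3$ at $B_t$. Then
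\[
\frac d{dt}\PP(D(B_t)>r)=c\,\EE\left[(\ell p_3-p_2)1_{D(B_t)=r}\right]\ge-4cj^{-4}.
\]
Since $\PP(D(B_0)>r)\ge\psi$, a block of Poisson$(cj^2)$ 3-clauses raises $D(B')$ with probability at least $\psi-4cj^{-4}$. Now $T$ consists of $j^5$ independent blocks. So either $\psi\le8cj^{-4}$ or $\PP(D(B+T)=r)\le e^{-4cj}$.
\end{proof}

\begin{prop}\label{p62}
If $e(\alpha)=0$ and $\alpha'<\alpha$, then $\Phi_{\alpha'n}$ is satisfiable with high probability.
\end{prop}
\begin{proof}
Let $n$ be large and write $D_t=D(\Phi_t)$. For an integer $1\le m\le n$, put $j=\lceil(n/m)^{2/15}\rceil$ and $L=2cj^7$. Write $\Phi_t^v$ for the formula left on deleting the variable $v$. Fix $t\le\alpha n$ and consider the event
\[
E_v=\{D(\Phi_{t+L}^v)<D_t\}.
\]
Put $B=\Phi_t^v$. Since $D_t\le D(B)+1$, on $E_v$ we have both $D_t>D(B)$ and $D(\Phi^v_{t+L})=D(B)$. Given $B$, these two events are independent.

The first requires that each value of $v$ leaves a family of 2-clauses which raises $D(B)$. The two families are independent and Poisson, with mean $3t/(2n)\le c$. The second requires that $D(B)$ is unchanged by a Poisson number of random 3-clauses, with mean $L(1-3/n)\ge cj^7$. So $\PP(E_v)\le Kj^{-8}$, by Lemma \ref{l61} and monotonicity.

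If $D_{t+L}=D_t\ge m$, then $E_v$ holds for every $v$ in a smallest deletion set for $\Phi_{t+L}$. Hence
\[
\PP(D_{t+L}=D_t\ge m)\le K(n/m)j^{-8}.
\]
On the other hand, the times $t$ with $m\le D_t<2m$ and $D_{t+L}>D_t$ have total length at most $mL$. So the expected time up to $\alpha n$ during which $m\le D_t<2m$ is at most
\[
mL+K(n^2/m)j^{-8}\le Kn(m/n)^{1/15}.
\]
Fix $\varepsilon\in(0,1)$ and sum over the powers of two $m\le\varepsilon n$. Since $D_t$ is non-decreasing,
\[
(\alpha-\alpha')\,\PP(D_{\alpha'n}\ge1,\ D_{\alpha n}\le\varepsilon n)\le K\varepsilon^{1/15}.
\]
But $e(\alpha)=0$ implies that $\PP(D_{\alpha n}>\varepsilon n)\to0$. As $\varepsilon$ is arbitrary, $\PP(D_{\alpha'n}\ge1)\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
\begin{proof}
Choose $\alpha'\in(\alpha,301/75)$. By Propositions \ref{p52} and \ref{p62}, $\Phi_{\alpha'n}$ is satisfiable with high probability. With high probability it also contains the first $\lfloor\alpha n\rfloor$ clauses of the process.
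\end{proof}

\subsection{Proof of Theorem \ref{t3}}
\begin{proof}
For a clause $Q$, let $\bar Q$ be the clause with every literal reversed. An assignment gives $Q$ a true and a false literal precisely when it satisfies the pair $Q+\bar Q$. If $B$ is satisfiable, then at least one of $B+Q$ and $B+\bar Q$ is satisfiable. Hence, for a random $k$-clause $Q$,
\[
\PP(B+Q+\bar Q\text{ is unsatisfiable})\ge2\,\PP(B+Q\text{ is unsatisfiable}).
\]
Fix $r'<r$. For $t\in[0,1]$, let $B_t$ consist of Poisson$((1-t)r'n)$ random pairs and, independently, Poisson$(2tr'n)$ random $k$-clauses. By the last display, the probability that $B_t$ is satisfiable has non-negative derivative in $t$. At $t=0$ it is bounded away from $0$ as $n\to\infty$, by hypothesis. So the same holds at $t=1$, and $r_k\ge2r'$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHMU} D. Achlioptas, S. H. Hassani, N. Macris and R. Urbanke. Bounds for random constraint satisfaction problems via spatial coupling. \emph{Proc. 27th ACM--SIAM Symposium on Discrete Algorithms} (2016), 469--479.
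\bibitem{AM} D. Achlioptas and C. Moore. Random $k$-SAT: two moments suffice to cross a sharp threshold. \emph{SIAM J. Comput.} 36 (2006), 740--762.
\bibitem{AP} D. Achlioptas and Y. Peres. The threshold for random $k$-SAT is $2^k\log2-O(k)$. \emph{J. Amer. Math. Soc.} 17 (2004), 947--973.
\bibitem{AV} D. Achlioptas and F. Vorobyev. The random $k$-SAT threshold is at most the survey propagation prediction. arXiv:2611.40512 (2026).
\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68 (2003), 214403.
\bibitem{ACGM} P. Ayre, A. Coja-Oghlan, P. Gao and N. M\"uller. The satisfiability threshold for random linear equations. \emph{Combinatorica} 40 (2020), 179--235.
\bibitem{BCR} C. Berg, J. P. R. Christensen and P. Ressel. \emph{Harmonic Analysis on Semigroups}. Springer, 1984.
\bibitem{Car} G. Carenini. A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC Report TR26-229 (2026).
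\bibitem{CF} M.-T. Chao and J. Franco. Probabilistic analysis of two heuristics for the 3-satisfiability problem. \emph{SIAM J. Comput.} 15 (1986), 1106--1118.
\bibitem{DN} R. W. R. Darling and J. R. Norris. Structure of large random hypergraphs. \emph{Ann. Appl. Probab.} 15 (2005), 125--152.
\bibitem{DSS} J. Ding, A. Sly and N. Sun. Proof of the satisfiability conjecture for large $k$. \emph{Ann. of Math.} 196 (2022), 1--388.
\bibitem{HS} M. Hajiaghayi and G. B. Sorkin. The satisfiability threshold of random 3-SAT is at least 3.52. arXiv:math/0310193 (2003).
\bibitem{KKL} A. C. Kaporis, L. M. Kirousis and E. G. Lalas. The probabilistic analysis of a greedy satisfiability algorithm. \emph{Random Structures Algorithms} 28 (2006), 444--480.
\bibitem{LM} R. J. Lindahl and P. H. Maserick. Positive-definite functions on involution semigroups. \emph{Duke Math. J.} 38 (1971), 771--782.
\bibitem{MMZ} S. Mertens, M. M\'ezard and R. Zecchina. Threshold values of random $K$-SAT from the cavity method. \emph{Random Structures Algorithms} 28 (2006), 340--373.
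\bibitem{MRS} A. Montanari, F. Ricci-Tersenghi and G. Semerjian. Clusters of solutions and replica symmetry breaking in random $k$-satisfiability. \emph{J. Stat. Mech.} (2008), P04004.
\bibitem{OAI} OpenAI. Computing the random 3-SAT threshold. Preprint, github.com/openai/math (2026).
\bibitem{Pan13} D. Panchenko. Spin glass models from the point of view of spin distributions. \emph{Ann. Probab.} 41 (2013), 1315--1361.
\bibitem{Pan26} D. Panchenko. The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula. arXiv:2611.35973 (2026).
\bibitem{Res} P. Ressel. De Finetti-type theorems: an analytical approach. \emph{Ann. Probab.} 13 (1985), 898--922.
\end{thebibliography}
\end{document}
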